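# IRREDUCIBLE SYMPLECTIC MANIFOLDS WITH $b_2\ge 23$

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

O'Grady [OG] showed that his ten-dimensional irreducible symplectic manifold $\widetilde{\mathcal M}_4$ is new by proving that $b_2(\widetilde{\mathcal M}_4)\ge24$. We will prove that this inequality characterizes it among irreducible symplectic (i.e. compact hyperkähler) manifolds of all dimensions, and that $b_2=23$ characterizes Beauville's Hilbert schemes.

**(0.1) Theorem.** *Let $X$ be an irreducible symplectic manifold of dimension $2n$ with $b_2(X)\ge23$. Then either $b_2(X)=23$ and $X$ is a deformation of $K3^{[n]}$, or $b_2(X)=24$, $n=5$ and $X$ is a deformation of $\widetilde{\mathcal M}_4$.*

This was known for $n=2$ [G, FWZ2], $n=3$ [FWWZ, FWZ3] and $n\ge10$ [FWZ1]. The remaining range $4\le n\le9$ contains O'Grady's example. There [FWZ4] gives $b_2\le 8n+14$, and announces $b_2\le24$ for $n=4$. Our proof works for all $n$. It rests on a classification of Lagrangian fibrations over $\mathbf P^n$ which does not require a smooth total space; see (1.1.1) for the terminology.

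**(0.2) Theorem.** *A large Lagrangian variation on $\mathbf P^n$ is one of the following:*

(a) *$H^1$ of the hyperplane sections of a $K3$ surface of degree $2n-2$ in $\mathbf P^n$ with Picard number one;*

(b) *the anti-invariant $H^1$ of the inverse images of plane curves of degree $k$ in a double plane branched along a smooth sextic, where $n=k(k+3)/2$;*

(c) *$H^3$ of the hyperplane sections of a cubic fourfold which is smooth or has one node.*

The framework is due to Fu, Wang and Zheng [FWZ1]. They introduced the finite local system $W$, its roots and its evaluation maps, the use of cup products (Lemma (3.2.1) and the bound $r\ge n-1$), the passage to a surface, and the idea of excluding (b) by integral vanishing cycles. Their argument leaves out the exceptional root systems. We treat these with two inequalities for the discriminant, (2.2.1) and (2.3.1), which eventually produce the cubic fourfold. The local terms in these inequalities are tropical moments as in [dJS]. The numbers $c_i$ of (3.3) are modelled on Kanev's Prym–Tyurin exponents and Krämer's Chern–Mather classes [Ka, Kr].

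Section 1 attaches a root system to a Lagrangian variation. Section 2 proves the two inequalities, and Section 3 deals with cup products. Theorem (0.2) is proved in Section 4 and Theorem (0.1) in Section 5. Only the last section uses the recent preprints on the SYZ conjecture, on bases of Lagrangian fibrations and on multiple fibers; what we need from them is stated in (5.1).

## 1. Lagrangian variations and their root systems.

We restrict a variation to a general line and split its cohomology into a constant part and a part $W$ with finite monodromy. Components of the discriminant of degree at least two give reflections of $W$. Hyperplanes are handled by induction on $n$.

### 1.1. Definition and local structure.

Let $V$ be a polarizable rational variation of Hodge structure on $U=\mathbf P^n\setminus\Delta$, of type $(1,0)+(0,1)$ and rank $2n$, admitting an invariant lattice. Here $\Delta$ is the hypersurface along which the monodromy is non-trivial. Let $\mathcal E$ be the lowest Hodge sheaf of the Hodge module $IC(V)$ [S]. It is torsion-free, and in codimension one it is the intersection of $V^{1,0}$ with the Deligne extension $V^{>-1}$. A class $\sigma\in IH^1(\mathbf P^n,V)^{2,0}$ is a closed one-form with values in $\mathcal E$, hence a map from the tangent sheaf $\mathcal T$ to $\mathcal E$.

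**(1.1.1) Definition.** $V$ is *Lagrangian* if some $\sigma\colon\mathcal T\to\mathcal E$ is an isomorphism in codimension one, hence everywhere. Let $T\subset IH^1(V)$ be the smallest rational Hodge substructure containing $\sigma$. We say $V$ is *large* if $\dim T\ge21$ and $\operatorname{End}T=\mathbf Q$.

For a component $D$ of $\Delta$, with local monodromy $\tau=\tau_D$, set $\kappa_D:=\deg D\cdot\operatorname{rk}(\tau-1)$. Let $\kappa:=\sum\kappa_D$.

**(1.1.2) Lemma.** *Let $V$ be Lagrangian.*

1. *Either $\tau$ is a transvection ("type I"), or it has no eigenvalue $1$ on some symplectic plane and is the identity on the orthogonal complement.*
2. *If $D$ is a hyperplane and $n\ge2$, the weight-one part $V_D$ of $V^\tau$ is a Lagrangian variation on $D$, with the same $T$.*

**Proof.** Let $t$ be an equation of $D$ at a general point, and $v$ a coordinate vector field tangent to $D$. Since $\sigma$ is closed,
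$$\nabla_{t\partial_t}\sigma(v)=t\nabla_v\sigma(\partial_t)\in V^{>0}.$$
Hence $\sigma(v)\in V^{\ge0}$, and its limit on $D$ is $\tau$-invariant. A section of $\mathcal E$ with limit zero lies in $t\mathcal E$, so these $n-1$ limits are independent. Thus $V_D$ has rank at least $2n-2$, with equality because $\tau\ne1$. This gives Item 1. It also shows that $\sigma(v)$ has an invariant limit only if $v$ is tangent to $D$.

For Item 2, the shifted restriction of $IC(V)$ to $D$ is the kernel of $\log\tau$ on the unipotent nearby cycles, and has $IC(V_D)$ as a quotient. We get a morphism $IH^1(V)\to IH^1(V_D)$ taking $\sigma$ to its limit $\sigma_D$. By strictness, every local section of the lowest Hodge sheaf of $IC(V_D)$ is the limit of some $\sigma(v)$, and $v$ is tangent to $D$. So $\sigma_D$ is surjective, hence an isomorphism. Since $T$ is simple, it injects into $IH^1(V_D)$. **q.e.d.**

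Set $c(D)=0$ in type I. Otherwise one generator of $\mathcal E$ has exponent $-c(D)$, where $0<c(D)<1$ and $e^{2\pi i c(D)}$ is an eigenvalue of $\tau$. After semistable reduction, the Hodge bundle has normalized degree
$$n+1-\sum c(D)\deg D\tag{1.1.3}$$
over a general line.

**(1.1.4) Lemma.** *A projective surface with $p_g=1$ whose transcendental lattice has rank at least $21$ is birational to a $K3$ surface of Picard number one. In particular it is not elliptic.*

**Proof.** By Noether's formula the minimal model has $b_2=22-8q-K^2$. So $q=K^2=0$ and the Picard number is one. **q.e.d.**

Thus there is no large variation on $\mathbf P^1$. **Until the end of Section 4, $V$ is large and $n\ge2$.**

### 1.2. Restriction to a line.

**(1.2.1) Lemma.** *$V_{\mathbf C}$ is irreducible. In particular $V$ is not isotrivial, and its monodromy is infinite.*

**Proof.** A flat endomorphism of type $(0,0)$ acts by a scalar on $\mathcal E=\mathcal T$, and likewise on $V^{0,1}$. If $V_{\mathbf C}$ is reducible there is a non-scalar one, so $V^{1,0}$ is flat and irreducible. If $V^{1,0}\not\cong V^{0,1}$, then $\operatorname{End}V$ is an imaginary quadratic field acting on $T$. If $V^{1,0}\cong V^{0,1}$, then $h^{2,0}=h^{0,2}=1$ gives $\dim IH^1(V)=4$. Both are absurd. **q.e.d.**

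Let $L$ be a general line. Then $H^1(L,j_*V)$ has $h^{2,0}=h^0(\mathcal T|_L\otimes K_L)=1$, and its invariant part as $L$ moves is $IH^1(V)$. The orthogonal complement $W$ has type $(1,1)$. Up to sign, cup product is a positive definite form $(\ ,\ )$ on $W$, so the monodromy group $G$ of $W$ is finite. Set $r:=\dim W$. The Euler characteristic of $j_*V$ gives
$$\kappa=4n+\dim IH^1(V)+r\ \ge\ 4n+21+r.\tag{1.2.2}$$

We use two standard facts.

*The Radon transform* [Br] is an involutive equivalence on perverse sheaves modulo constant ones, and it acts on characteristic cycles by projective duality. In particular the non-constant part of the cohomology of the hyperplane sections of a simple perverse sheaf is irreducible or zero. Applied to $V$ on a general plane $\Pi$, it gives a simple perverse sheaf $R$ on $\Pi^\vee$ with generic stalk $W$ and middle hypercohomology $IH^1(V)$ (cf. [FWZ1, Lemma 2.7]). The singular curves of $R$ are lines and the duals of the non-linear components of $\Delta\cap\Pi$.

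*Picard–Lefschetz.* Suppose a line becomes simply tangent to a curve along which a local system has monodromy $\tau$. Two punctures collide along an arc. The vanishing cycles are $x\otimes\text{arc}$ with $x\in\operatorname{Im}(\tau-1)$, and monodromy acts on them by $-\tau$. If $\tau$ preserves an alternating form $\theta$, then $(\tau-1)y\otimes\text{arc}$ has self-intersection $\pm2\theta(y,\tau y)$.

**(1.2.3) Lemma.** *Suppose $\Delta$ has a non-linear component. Then $W$ is non-zero and absolutely irreducible. Each non-linear $D$ has type I, or $\tau_D$ has order $6$, $4$ or $3$. The monodromy $g_D\in G$ around the lines tangent to $D$ is accordingly a reflection, or a plane rotation of order $3$, $4$ or $6$.*

**Proof.** If $W=0$, then $R$ comes from a weight-one variation on a curve. This curve is not a line, since $\Delta$ is not a union of hyperplanes. So it is dual to a component $D$, and the variation has rank $\operatorname{rk}(\tau_D-1)\le2$. Then $T$ lies in $H^2$ of an elliptic surface with $p_g=1$, contradicting (1.1.4).

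Thus $R=IC(W)$. As $G$ is finite, $-\tau_D$ has no eigenvalue $1$ on the vanishing cycles. Now apply (1.1.2). **q.e.d.**

Fix an invariant lattice $V_{\mathbf Z}$ and a rational polarization $\theta$, and let $\Lambda^0$ be the lattice of elements of $W$ which come from $H^1(L,j_*V_{\mathbf Z})$. Let $w(D)$ be the least non-zero value of $|\theta(y,\tau_Dy)|$ on $V_{\mathbf Z}$. For non-linear $D$, Picard–Lefschetz gives
$$\alpha_D\in\Lambda^0\cap\operatorname{Im}(g_D-1),\qquad(\alpha_D,\alpha_D)=2w(D).\tag{1.2.4}$$

If $g_D$ is a rotation by $\zeta$, identify $(g_D-1)\Lambda^0$ with $\mathbf Z[\zeta]$. Then $\Lambda^0$ projects onto $(\zeta-1)^{-1}\mathbf Z[\zeta]$, on which $2\operatorname{Re}$ is integral. So the reflection in $1$ preserves $\Lambda^0$, and $g_D$ is a product of two reflections of $\Lambda^0$.

Let $\Phi$ be the root system of all reflections of $\Lambda^0$. Since $W$ is irreducible, $\Phi$ spans $W$ and $G$ permutes its components transitively. The *type* of $\Phi$ is the Coxeter type of a component. A *frame* is a $G$-invariant set $\{\pm e_i\}$, where the $e_i$ form a rational orthogonal basis of $W$. Types $A_1$, $A_3$, $B_m$ and $D_m$ $(m\ge5)$ have frames.

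### 1.3. The induction.

Assume Theorem (0.2) for $n-1$. If $\Delta$ contains a hyperplane $D_0$, then $V_{D_0}$ is in the list. Each component of its discriminant lies in a second component of $\Delta$, since otherwise $V_{D_0}$ would be unramified there.

The dual of a $K3$ surface in $\mathbf P^{n-1}$ has degree $6n+12$. The plane curves of degree $k$ tangent to a sextic form a hypersurface of degree $12k+18$. The dual of a cubic as in (c) has degree at least $46$. A component of $\Delta$ of degree at least $6n+6$ has type I, because (1.1.3) is positive. So we are in one of three cases.

(A) $\Delta$ contains no hyperplane.

(B) $V_{D_0}$ is as in (b) with $k\ge3$, so that $n\ge10$.

(C) $n\ge3$, and $\Delta$ contains a hyperplane and a component of type I and degree at least $6n+6$ (at least $42$ if $n=5$).

In all three cases (1.2.3) applies.

**(1.3.1) Lemma.** *The connected algebraic monodromy group of $V$ is irreducible if $n\ge3$, and is $Sp_{2n}$ if $n\ge4$.*

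**Proof.** The group is semisimple and non-trivial. In case (A) we argue as in [FWZ1, Prop. 2.4]. The monodromy is generated by the $\tau_D$ of (1.2.3). These cannot permute the isotypic components, which have dimension at least two, without having the eigenvalue $-1$. Nor can they preserve a non-trivial tensor decomposition when $2n\ge6$.

In cases (B) and (C) the irreducible constituents have equal dimension, which is at least $2n-2$ because $V_{D_0}$ has monodromy $Sp_{2n-2}$.

Finally, by [FWZ1, Lemma 2.3], a subgroup of $Sp_{2n}$, $n\ge4$, with irreducible identity component and containing an element like $\tau_D$ is Zariski dense. **q.e.d.**

### 1.4. Sections and quadratic forms.

Let $A\to U$ be the abelian scheme with homology $V_{\mathbf Z}$. We identify $V$ with its dual.

**(1.4.1) Lemma.** *On a smooth projective model of $A$ over $\mathbf P^n$, the class $\sigma$ is represented by a holomorphic two-form which vanishes on every fiber and satisfies $[2]^*\sigma=2\sigma$.*

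**Proof.** By the decomposition theorem $IC(V)$ is a summand of the direct image. By duality, $\operatorname{Gr}_F^0$ of its de Rham complex is the sheaf $\mathcal E^\vee=\Omega^1$. So $\bar\sigma\in H^2(\mathcal O)$ comes from $H^1(\mathbf P^n,\Omega^1)$, and vanishes over affine open sets. Hence $\sigma$ vanishes on the fibers. Now take its eigencomponent for $[2]^*$. **q.e.d.**

Let $A^0$ be the identity component of the Néron model, defined outside codimension two. Its Lie algebra is $\Omega^1$. By the exponential sequence each $\lambda\in\Lambda^0$ is the class of a section $s_\lambda$ of $A^0$ over $L$. These rational curves form a family over a finite cover of the space of general lines. The pull-back of $\sigma$ descends to a closed two-form $\sigma_\lambda$ on that cover.

Write $L=\mathbf P(S)$ and $Q=\mathbf C^{n+1}/S$. Since $A_x$ is Lagrangian, $\sigma_\lambda$ vanishes on the space $\Sigma_x\cong\mathbf P^{n-1}$ of lines through $x$. This says that $\sigma_\lambda\in\wedge^2S\otimes\operatorname{Sym}^2Q^*$. So $\sigma_\lambda$ is a quadratic form $q_\lambda$ on $Q$, linear in $\lambda\in W$. The *rank* of a rational vector $\lambda$ is the generic rank of $q_\lambda$.

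Let $x$ be very general, and let $Z\to\Sigma_x$ be the normal $G$-cover defined by $W$. It is irreducible, as is the restriction to $\Sigma_x$ of any irreducible finite cover of the Grassmannian [FWZ1, Lemma 3.1]. For $\lambda$ sufficiently divisible, evaluation at $x$ gives $ev_\lambda\colon Z\dashrightarrow A_x$. For $a\in V_x$ set $a_\lambda:=ev_\lambda^*a$, and extend linearly in $\lambda$. If $a\in V_x^{1,0}=\mathcal T_x$, then
$$a_\lambda=q_\lambda(a,\cdot).\tag{1.4.2}$$

So the rank of $\lambda$ is the dimension of the image of $ev_\lambda$. If it is zero, the $s_\lambda$ come from one section over $U$, and $\lambda=0$. Restricting the classes $a_\lambda$ to the pencil $x^\vee\subset\Pi^\vee$ gives a non-zero flat map, hence an embedding
$$V_x\hookrightarrow H^1(x^\vee,j_*W).\tag{1.4.3}$$

## 2. Two bounds for the discriminant.

We compute the Beauville–Bogomolov square of two kinds of divisors: theta divisors, and divisors swept out by the curves $s_\lambda(L)$. Each singular fiber lowers the square, and the square is bounded below.

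### 2.1. The intersection form.

A *model* is a normal projective compactification of the pull-back of $A$ to a generically finite cover $B'\to\mathbf P^n$, mapping to $B'$. For $\mathbf Q$-Cartier divisors let $[F,F']$ be $\int FF'(\sigma\bar\sigma)^{n-1}$, normalized by
$$[F,\ell]=\mu\quad\text{if }F\text{ has class }\mu\theta\text{ on the fibers},$$
where $\ell$ is the pull-back of a hyperplane.

This form is compatible with pull-back. It is non-negative on effective divisors with no common component, hence negative semi-definite on vertical divisors. By (1.4.1) divisors lying over codimension two are in its kernel, and we ignore them. By the projection formula, a divisor from $B'$ pairs with vertical and with symmetric divisors as a multiple of $\ell$ does, the multiple being its normalized degree over a line.

Take $B'$ with a high level structure, enlarging it when needed. Let $M$ be the symmetric $\mathbf Q$-line bundle of class $\theta$ which is trivial along the zero section.

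*Components of type I.* Let $\delta$ be the primitive vanishing cycle. Write $(\tau-1)V_{\mathbf Z}=b\mathbf Z\delta$ and $\theta(\delta,V_{\mathbf Z})=\epsilon\mathbf Z$, so that $w(D)=b\epsilon$. For each $N$, Mumford's construction [FC] gives a model whose fiber over $D$ is a cycle of $\mathbf P^1$-bundles indexed by $\frac1N\mathbf Z/\mathbf Z$. The bundle $M$ has an extension $M_N$ of degree $\epsilon/N$ on each ruling.

Vertical divisors correspond to piecewise linear functions $\varphi$ on $\mathbf R/\mathbf Z$, the constant $1$ being the pull-back of $D$. The degree of $\varphi$ on a ruling is $N/b$ times its second difference. On each component $\sigma^{n-1}$ comes from the common base of the rulings. Hence, as $N\to\infty$,
$$[\varphi,M_N]\to\deg D\int_0^1\varphi,\qquad[\varphi,\varphi]\to-\frac{\deg D}{w(D)}\int_0^1(\varphi')^2.\tag{2.1.1}$$
We have $[2]^*M_N=4M_{2N}$, and $[2]^*$ multiplies the form by $4$. So $[M_{2N},M_{2N}]=\frac14[M_N,M_N]$, and $[M_N,M_N]\to0$ as $N$ is repeatedly doubled.

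*Components with $\tau$ of finite order $m\ge3$.* There is good reduction after ramification of order $m$. The special fiber is $A'+A''$, where $A'$ is an elliptic curve and $A''$ is the connected fixed locus. These meet in $(\theta\cdot A')/w(D)$ points. On the special fiber $\sigma^{n-1}$ comes from the quotient by $A'$. So the exceptional divisor $F$ of the blow-up of $A''$, or of a torsion translate of it, satisfies
$$[F,M]=0,\qquad[F,F]=-\frac{\deg D}{m\,w(D)}.\tag{2.1.2}$$

### 2.2. Theta divisors.

Suppose $\theta$ is integral, with $\chi$ sections on a fiber. Set $t(D):=b/\epsilon$ in type I, so that $\tau=1\pm t(D)\theta(\cdot,\delta)\delta$. Set $t(D):=12/m$ if $\tau$ has order $m\in\{4,6\}$ and $\theta$ is unimodular on its plane. Otherwise set $t(D):=6c(D)$.

**(2.2.1) Proposition.** *The sum $\sum t(D)\deg D$ is at most $6n+6$ if $\chi>1$, and at most $6n+18$ if $\chi=1$.*

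**Proof.** The classical theta functions are sections of $M\otimes(\text{Hodge line bundle})^{1/2}$. Let $\Theta$ be the horizontal part of the divisor of a general linear combination with constant coefficients.

In type I the Fourier expansion shows that the order of vanishing along the vertical components is
$$\varphi(u)=\frac{w(D)}2\operatorname{dist}\Big(u,\ u_0+\tfrac1\epsilon\mathbf Z\Big)^2$$
for some $u_0$. Here $\int\varphi=t(D)/24$ and $w(D)^{-1}\int(\varphi')^2=t(D)/12$. By (2.1.1), $D$ lowers $[\Theta,\Theta]$ by $t(D)\deg D/6$.

If $\tau$ has order $4$ or $6$ and a unimodular plane, the special fiber is a polarized product with $A'$ principal. All theta functions then vanish on a translate of $A''$. Blowing it up lowers $[\Theta,\Theta]$ by $\deg D/m$. Any other vertical vanishing can only lower the square. With (1.1.3) and $c(D)\ge1/m$ we get, in the limit,
$$[\Theta,\Theta]\le n+1-\tfrac16\sum t(D)\deg D.$$

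If $\chi>1$, the linear system on a general fiber has no fixed component. Indeed the fixed part has an invariant class, so it would be ample, forcing $\chi=1$ [BL, 4.3.1]. Two general choices of $\Theta$ then give $[\Theta,\Theta]\ge0$.

If $\chi=1$, a general section of $\Omega^1(2)$ gives a vertical vector field with values in $2\ell$. It is regular on Mumford's models. It also lifts to the blow-ups, because its component along $A'$ vanishes on the special fiber. Differentiating the equation of $\Theta$ gives a section of $\mathcal O_\Theta(\Theta+2\ell)$ which is non-zero on each component. Thus $[\Theta,\Theta]\ge-2$. **q.e.d.**

Call $V$ *principal* if some invariant lattice has a principal polarization. Then the planes of order $4$ or $6$ are unimodular, since their discriminant groups are symplectic and of order at most $2$. So $t(D)\deg D\ge\kappa_D$ for all $D$, and (1.2.2) gives:

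**(2.2.2) Corollary.** *If $V$ is principal, then $r\le2n-3$.*

### 2.3. Ruled divisors.

Let $\lambda\in\Lambda^0$ have rank $n-1$. The curves $\beta=s_\lambda(L)$ sweep out a divisor $E\subset A^0$, of class $\mu\theta$ on the fibers. Let $\beta_0$ be the zero section over $L$. For non-linear $D$ set $\nu_D:=w(D)\deg D/12$ in type I, and $\nu_D:=w(D)\deg D/m$ if $\tau$ has order $m$. Note that $12\nu_D\ge w(D)\kappa_D$.

**(2.3.1) Proposition.** *We have $E\cdot\beta-E\cdot\beta_0=\mu(\lambda,\lambda)/2$, and*
$$-2\le E\cdot\beta\le\mu\Big((\lambda,\lambda)-\sum\nu_D\Big).$$

**Proof.** Differentiating as above gives a non-zero section of $\mathcal O_E(E+2\ell)$, whence $E\cdot\beta\ge-2$.

Work on models containing the pull-back of $A^0$. On $E$ the form $\sigma$ comes from the parameter space of the curves $\beta$. So $[E,F]$ is proportional to $F\cdot\beta$, and taking $F=\ell$ gives
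$$[E,F]=\mu\,F\cdot\beta.$$

Let $E'=\frac12(E+[-1]^*E)$. The difference $E-E'$ defines a rational section of the dual abelian scheme over $\mathbf P^n$. Its class lies in $IH^1(V)$, which is orthogonal to $\lambda$. Hence $E'\cdot\beta=E\cdot\beta$, and $[E',E']=\mu E\cdot\beta$. Write
$$E'=\mu M_N+y\ell+Y,$$
with $Y$ vertical and $[Y,M_N]=0$. Since $M_N\cdot\beta=(\lambda,\lambda)/2$, we get the first assertion. Pairing with $M_N$ gives $y\to\mu(\lambda,\lambda)/2$. Thus, in the limit,
$$\mu E\cdot\beta=\mu^2(\lambda,\lambda)+[Y,Y].$$

Test $Y$ against the vertical divisors $\psi_D$, where $\psi_D=u^2-u+\frac16$ in type I and $\psi_D=F$ otherwise. In the limit they are orthogonal to $M_N$ and to each other. The curve $\beta$ stays in $A^0$, so $[Y,\psi_D]=\mu\,\psi_D\cdot\beta$ equals $\mu\deg D/6$ and $\mu\deg D/m$ respectively. By Cauchy–Schwarz, (2.1.1) and (2.1.2), we get $-[Y,Y]\ge\mu^2\sum\nu_D$. **q.e.d.**

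**(2.3.2) Corollary.** *Suppose also that $(\lambda,\lambda)\le(\alpha_D,\alpha_D)$ for all non-linear $D$, and scale $\theta$ so that $(\lambda,\lambda)=2$. Then $w(D)\ge1$, $\mu$ is an integer, and the sums over non-linear $D$ satisfy*
$$\sum w(D)\kappa_D\le12\sum\nu_D\le24+24/\mu.$$

### 2.4. Polarizations coming from roots.

The following $G$-invariant lattices $\Lambda\subset W$ will be called *admissible*. Each is rescaled so that the indicated generators have norm $2$.

- For types $A_m$ $(m\ge4)$ and $E_m$: the root lattice. Set $p=1$.
- For a frame: the two lattices generated by the $e_i$ and by the $e_i\pm e_j$. Set $p=2$. (If $r=1$ there is only the first, and $p=1$.)
- For types $D_4,F_4$ (respectively $A_2,G_2$): the two lattices generated by the roots of one length of $F_4$ (respectively $G_2$) in each component. Set $p=2$ (respectively $p=3$).

When $p>1$, the reflections of the other kind are defined by vectors of $\Lambda$ of norm $2p$.

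**(2.4.1) Lemma.** *To an admissible $\Lambda$ one can attach an invariant lattice $V_\Lambda$ with an integral polarization such that, for non-linear $D$:*

1. *$t(D)\ge2/(\alpha,\alpha)$ if $g_D$ is the reflection in $\alpha\in\Lambda$;*
2. *$t(D)=2$ if $g_D$ has order $3$ and its plane is spanned by roots of norm $2$.*

*If this polarization is principal, then it is given by cup product in (1.4.3), and for $a\in V_\Lambda$, $\lambda\in\Lambda^\vee$ the class $a_\lambda$ is integral on a resolution of $Z/G_\lambda$.*

**Proof.** When $x$ approaches $D$, the pencil $x^\vee$ becomes tangent to the dual of $D\cap\Pi$. The vanishing cycles $\alpha\otimes\text{arc}$ lie in $V_x$, because $\operatorname{rk}(g_D-1)=\operatorname{rk}(\tau_D-1)$. Let $V_\Lambda$ be spanned by all these cycles, for $D$ and $\alpha$ as in Items 1 and 2. (If there are none, take any non-principal polarization.)

Two such cycles meet integrally. A crossing contributes $(\alpha,\alpha')$. A common end contributes $(\alpha,(g_D-1)^{-1}\alpha')$ modulo integers, and this is integral for $A_1$ and $A_2$ in an even lattice.

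A reflection gives $\tau_D=1\pm\frac2{(\alpha,\alpha)}(\cdot,\delta)\delta$ with $\delta=\alpha\otimes\text{arc}$, which proves Item 1. In Item 2 the cycles are those of the cusp $y^3=x^2$, and span a unimodular plane. Finally, a loop with coefficient in $\Lambda^\vee$ meets $V_\Lambda$ integrally. **q.e.d.**

Call $\Lambda$ *principal* if $V_\Lambda$ is. When $p>1$, the two values of $t(D)\deg D$ for a non-linear $D$ add up to at least $(1+1/p)\kappa_D$. So (2.2.1) gives:

**(2.4.2) Corollary.** *In case* (C) *some admissible lattice is principal. In case* (A), *if none is, then $\kappa\le6n+6$, $8n+8$ or $9n+9$ according as $p=1,2$ or $3$.*

## 3. Cup products on $Z$.

In this section $n\ge3$. We show that, in the absence of vectors of rank one, only a few root systems are possible.

### 3.1. Invariant classes.

By (1.3.1), $A_x$ is simple. Hence $ev_\lambda$ is a morphism [FWZ1, Lemma 3.3]: a curve in a fiber of its graph over $Z$ would generate $A_x$, yet by (1.4.2) the one-form given by the direction of $L$ would vanish on it. So $a_\lambda\in H^1(Z)$.

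The $G$-invariant cohomology of $Z$ is generated by the hyperplane class $h$ of $\Sigma_x$. Writing $a_i$ for the components in an orthonormal basis of $W$, we get
$$\sum_{i=1}^ra_ib_i=\omega(a,b)\,h,\tag{3.1.1}$$
where $\omega$ is the polarization induced by (1.4.3). Let $\eta_\lambda$ be the contraction of $a_\lambda b_\lambda$ with $\omega^{-1}$, i.e. the pull-back of a polarization by $ev_\lambda$. It is represented by a semi-positive form whose generic rank is the rank of $\lambda$. Its sum over an orthonormal basis is $nh$. In particular the images of the $q_\lambda$ span $Q^*$.

**(3.1.2) Lemma.** *We have $r\ge n-1$. If equality holds, $G$ is generated by reflections.*

**Proof.** The $(r+1)$-st power of (3.1.1) vanishes, while $h^{n-1}\ne0$. If $g$ fixes a divisor of $Z$ pointwise, the $a_\lambda$ with $\lambda\in\operatorname{Im}(g-1)$ vanish on it. The same argument then gives $\dim W^g\ge n-2$. Such elements generate $G$. **q.e.d.**

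### 3.2. Cubic covariants.

**(3.2.1) Lemma.** *Let $n\ge4$, and let $C\colon W^{\otimes3}\to W$ be equivariant. Then $C(a,b,c)_\lambda\in IH^3(Z)$ is a fixed linear combination of $\omega(a,b)hc_\lambda$, $\omega(a,c)hb_\lambda$ and $\omega(b,c)ha_\lambda$. In particular it vanishes for $a,b,c\in V^{1,0}_x$.*

**Proof.** (See [FWZ1, Prop. 3.5].) The lines through $x$ sweep out the blow-up of $\mathbf P^n$ at $x$. By the decomposition theorem $IH^3(\Sigma_x,W)$ is a summand of
$$IH^4(Bl_x\mathbf P^n,V)=IH^4(\mathbf P^n,V)\oplus V_x(-2).$$
The first summand is constant, and the copy of $V_x$ is spanned by the classes $ha$. Now apply the invariant theory of $Sp_{2n}$. **q.e.d.**

We use these relations on a resolution of $Z$.

**(3.2.2) Proposition.** *Let $n\ge4$, and assume no vector has rank one. Then the components of $\Phi$ have rank at least $n-1$, there is no frame, and type $A_m$ requires $n\le5$.*

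**Proof.** Let $W_1$ be the span of a component. Let $\Omega(a,b)$ be the part of (3.1.1) coming from $W_1$, and $\eta$ its contraction. Apply the lemma to $\sum_k(x_k,y_k)z_k$, summed over the components. We get $\eta c_\lambda=\gamma hc_\lambda$ for $\lambda\in W_1$, so $\eta^2=\gamma h\eta$.

If $\gamma=0$, the vectors of $W_1$ have rank one. So $\gamma\ne0$ and $\eta^{n-1}\ne0$, and the holomorphic forms $c_\lambda$, $\lambda\in W_1$, span the cotangent space at a general point. For holomorphic $a,b,c$ we have $\Omega(a,b)\wedge c_\lambda=0$, hence $\Omega(a,b)=0$. By monodromy $\Omega=\omega\,\eta/n$. As in (3.1.2), $\dim W_1\ge n-1$.

For a frame use $\sum x_iy_iz_ie_i$. Holomorphic triple products $a_eb_ec_e$ vanish, so $\eta_e^3=0$. Also $\eta_e^2=\gamma'h\eta_e$, so $\gamma'=0$ and $e$ has rank one.

For type $A_m$ and $n\ge6$, let $e$ run over the $m+1$ vertices of the regular simplex in $W_1$. Use $\sum(e,x)(e,y)(e,z)e$, summed over all components. For holomorphic $a,b,c$ the form $a_eb_ec_e$ is independent of $e$, and so is $\wedge^3q_e$. If the $q_e$ had rank three they would have the same image, although their images span $Q^*$. If they had larger rank they would differ by cube roots of unity, and two would coincide. So each $e$ has rank two.

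Next, $\xi(a):=(\eta_e-\gamma'h)a_e$ is independent of $e$ for some $\gamma'$. Multiply by $b_e$, contract, and sum over $e$. This gives $\sum\eta_e^2=\gamma'h\sum\eta_e$, so $\gamma'\ne0$. Since $e$ has rank two, $\eta_e^2\xi(a)=0$. Express $\xi(a)$ through another vertex $e'$, multiply by $\eta_{e'}b_{e'}$, and contract: $h\eta_e^2\eta_{e'}^2=0$. Summing over $e'$ and using $\eta\eta_e=\gamma h\eta_e$ gives $h^3\eta_e^2=0$. This is false, because $\dim Z\ge5$. **q.e.d.**

### 3.3. The numbers $c_i$.

Let $O\subset W$ be a finite $G$-invariant set of rational vectors, and $i\le n-1$. By invariance there is a number $c_i(O)$ such that
$$\sum_{\lambda\in O}a^1_\lambda\cdots a_\lambda^{2i}=c_i(O)\operatorname{Pf}\big(\omega(a^j,a^k)\big)\,h^i.$$
(For $n=3$ this needs only the irreducibility of $V$.) Then $\sum_O\eta_\lambda^i=c_i\frac{n!}{(n-i)!}h^i$. We record four properties.

(i) If $O$ is the orbit of $\lambda$, then $c_i\ge0$, and $c_i>0$ if and only if $\lambda$ has rank at least $i$.

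(ii) Let $p_{2i}(x)=\sum_O(\lambda,x)^{2i}$. By (3.1.1), a linear relation among the $p_{2i}$ whose coefficients are multiples of powers of $(x,x)$ remains true on substituting $(2i-1)!!\,c_i$ for $p_{2i}$ and $1$ for $(x,x)$.

(iii) If all vectors of $O$ have the same norm, then $c_1=|O|(\lambda,\lambda)/r$. The Khovanskii–Teissier inequalities, applied to each orbit, give
$$c_{i+1}\le c_i\,\frac{n(\lambda,\lambda)}{r(n-i)}.$$

(iv) If $\Lambda$ is principal and $O\subset\Lambda^\vee$, the $c_i$ are integers, by (2.4.1).

## 4. Proof of Theorem (0.2).

If $n=2$ we are in case (A) and $\kappa\ge30$. By (2.4.2) and (2.2.2), $r=1$. So $W$ defines a double plane with $p_g=1$ whose $H^2$ contains $T$, and by (1.1.4) we obtain (b) with $k=1$.

Let $n\ge3$. A vector of rank one will produce a $K3$ surface. If there is none we will find $n=5$ and a theta divisor with a triple point.

### 4.1. Vectors of rank one.

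**(4.1.1) Proposition.** *If some $\lambda$ has rank one, then $V$ is as in* (a) *or* (b).

**Proof.** *Step 1: a surface.* Up to a scalar $q_\lambda=y^2$, where $y\in\mathbf P^{n\vee}$ is a hyperplane containing $L=\langle x,x'\rangle$. The kernel of the closed form $\sigma_\lambda$ is $y\cdot dx=y\cdot dx'=0$. On its leaves $dy\wedge dx=dy\wedge dx'=0$, so $y$ is constant on them by Cartan's lemma. Thus $y$ sweeps out a surface $Y\subset\mathbf P^{n\vee}$. By (1.4.2) it is non-degenerate, so its degree $d$ is at least $n-1$.

The forms $\sigma_{g\lambda}$ with the same $y$ descend to the Stein factorization of the map to $Y$. Since $\lambda\mapsto\sigma_\lambda$ is injective, these vectors $g\lambda$ span a finite local system on an open subset of $Y$. Let $\mathcal L$ be an irreducible complex summand. Then $W_{\mathbf C}$ is a constituent of $\pi_*\mathcal L$, where $\pi\colon Y\to\Pi^\vee$ is the projection.

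By the Radon equivalence, $W_{\mathbf C}=\pi_*\mathcal L$ if $\mathcal L$ is non-trivial, and $W_{\mathbf C}=\pi_*\mathbf C/\mathbf C$ otherwise. Likewise $V$ is the non-constant part of $H^1(C,j_*\mathcal L)$, where $C$ is the normalization of a general hyperplane section.

*Step 2: $\mathcal L$ has rank one.* In case (C) this follows from $r\le2n-3$.

In case (B), project $Y$ from the point dual to $D_0$. The variation $V_{D_0}$ is the non-constant cohomology of the hyperplane sections of the image, with coefficients in the direct image of $\mathcal L$. Its discriminant contains the dual of a Veronese surface, with a transvection as monodromy. By biduality the image is that surface, and the direct image has rank one. So $\mathcal L$ has rank one and $Y$ is rational.

In case (A), suppose the rank is at least two. By (1.2.3) no $g_D$ can permute the summands $\mathcal L_y$ of $W$. So the normalization of $Y$ is branched over $\Pi^\vee$ only along lines. Hence $Y$ is developable with no edge of regression, i.e. a cone.

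The branch lines then pass through one point, corresponding to a line $L_0\subset\Pi$. We have $L_0\not\subset\Delta$, because $\Delta$ contains no hyperplane. Near $L_0$, the meridians of distinct branch lines act by braids supported near distinct points of $L_0\cap\Delta$, so they commute. But they generate the monodromy of $\pi$, which is the symmetric group $S_d$. Thus $d=2$ and $n=3$. In that case $r\ge4$, so $\kappa\ge37$, and (2.4.2) and (2.2.2) give a contradiction.

Since $W$ is self-dual, $\mathcal L$ has order $1$ or $2$. Let $S$ be a smooth model of $Y$ or of the double cover, with involution $\iota$. Then $T\subset H^2(S)$, and $p_g(S)$ equals $1$ or $1+p_g(Y)$ respectively.

*Step 3: $p_g(S)=1$.* Suppose $\mathcal L$ has order two and $p_g(Y)>0$. Let $K$ and $H$ be the canonical and hyperplane classes on a resolution of $Y$. Then $C$ is not hyperelliptic, and Clifford's theorem gives $r=d\ge2n-2$, with strict inequality if $KH>0$. So $V$ is not principal, and we are in case (A). The lines $\mathcal L_y$ give a frame, so $d\le4n-13$ by (2.4.2). In particular $d\ge 10$.

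Castelnuovo's lemma now gives $h^1(3H|_C)=0$, so that
$$p_g(Y)\le h^0(K|_C)+h^0((K-H)|_C).$$
By Clifford's theorem, either $p_g(Y)=1$ or $p_g(Y)\le KH-1$.

If $S$ were properly elliptic, $T$ would lie in the anti-invariant cohomology of its elliptic fibration. This is the cohomology of an elliptic surface with $p_g=1$, contradicting (1.1.4). So $S$ is of general type, and $p_g(Y)+1\ge\max(q,2q-4)$, where $q=q(S)$ [B1].

Let $2s$ be the number of branch points of $\mathcal L$ on $C$. The Prym variety has dimension $g(C)-1+s\le n+q$, so
$$2s\le2n+2q-d-KH.$$
Hence $2s\le4$ if $KH>0$, and $2s\le6$ if $KH=0$. In the latter case $Y$ has Kodaira dimension zero. By the Hodge index theorem, a curve of degree $b$ on it then has $2g-2\le b^2/d$. In both cases the projection to $\Pi^\vee$ of the branch curve of $\mathcal L$ has class at most $18$.

Apply (2.2.1) to the lattice generated by the $e_i\pm e_j$. We have $t(D)\deg D\ge\kappa_D$, except when $g_D$ is the reflection in some $e_i$ or has order $4$. In those cases the deficit is at most $\frac12\deg D$. Such a $g_D$ changes an odd number of signs, so $D\cap\Pi$ is dual to a component of the projected branch curve. Thus $\kappa\le6n+15$. This contradicts (1.2.2), which gives $\kappa\ge6n+19$.

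*Step 4.* By (1.1.4), $S$ is birational to a $K3$ surface of Picard number one. In particular $q(S)=0$, so $V^{1,0}=H^0(K_C+\eta)$, where $\eta$ is trivial or defines the double cover of $C$. By (1.4.2) this space consists of the linear forms times the residue of the two-form of $S$.

If $|K_C+\eta|$ had a base point, $C$ would be hyperelliptic and the moving part would be composed with the $g^1_2$. But $H$ is birational on $C$. So $K_S\cdot H=0$, and $H$ comes from the minimal model. If $\mathcal L$ is trivial we get (a). Otherwise the quotient of the $K3$ surface by $\iota$ has Picard number one, so it is $\mathbf P^2$, and we get (b). **q.e.d.**

### 4.2. The remaining root systems.

**(4.2.1) Proposition.** *Assume no vector has rank one. Then $n=5$, and there is $\lambda\in\Lambda^0$ of rank $4$ with $(\lambda,\lambda)\le(\alpha_D,\alpha_D)$ for all non-linear $D$.*

**Proof.** By (3.2.2), either $n=3$, or $\Phi$ has type $A_m$, $D_4$ or $F_4$ with $n\le5$, or it has type $E_m$ with $n\le9$. So we are not in case (B).

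If no admissible lattice is principal, (1.2.2) and (2.4.2) leave only $n=3$, $r=2$, $p=3$, and $n=5$, $r=4$. If some $\Lambda$ is principal then $r\le2n-3$, so $\Phi$ is irreducible when $n\ge4$. We go through the possibilities.

*$n=3$, $r=2$, $p=3$, no principal lattice.* By (3.1.2) all $g_D$ are reflections. Let $\kappa_1$ and $\kappa_2$ count the components belonging to short and long roots of $\Lambda^0$. Then $\kappa_1+\kappa_2\ge35$ and $\kappa_1+\kappa_2/3\le24$. A minimal vector has rank two, so $\kappa_1+3\kappa_2\le48$ by (2.3.2). These inequalities are incompatible.

*$n=5$, $r=4$.* By (3.1.2) and the absence of a frame, $G=W(F_4)$. View $q$ as a symmetric map $Q\times Q\to W_{\mathbf C}$. By (3.1.1) for holomorphic classes, $(q(a,v),q(b,v'))$ is symmetric in all four variables. Since $h^4\ne0$ we have $a_1a_2a_3a_4\ne0$, so $q(a,\cdot)$ is an isomorphism at a general point.

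Following É. Cartan, define $S_b$ by $S_bq(a,v)=q(b,v)$. The $S_b$ are commuting symmetric operators with cyclic vector $q(a,a)$, so they form a four-dimensional algebra. The form $q_\lambda$ is degenerate exactly when $\lambda$ is not cyclic, i.e. on a union of at most four hyperplanes. If these contained the short roots, we would get a $G$-invariant set of at most four proper subspaces spanned by roots. There is none, so a minimal vector of $\Lambda^0$ will do.

In the remaining cases $\Lambda$ is principal, and we use (i)–(iv).

*$\Lambda=A_1^r$ with $n=3$, or $\Lambda=A_m$.* For an orbit of minimal vectors of $\Lambda^\vee$, (iii) gives $c_2<1$, hence a vector of rank one. The one exception is $A_2$ with $n=3$, where (ii) gives $c_2=1/3$ for the six minimal vectors.

*$\Lambda=D_4$, $n=4$.* The $24$ minimal vectors of $\Lambda^\vee$ have $c_2=1$ and $c_3=0$. So they form one orbit, and $ev_\lambda$ maps $Z/G_\lambda$ onto a surface of minimal class in a principally polarized fourfold. A general one-form of the fourfold vanishes at $24$ smooth points of this surface. By Ran's theorem [R] the fourfold is a Jacobian and the surface is a translate of $\pm W_2$. There the number is at most $\binom62=15$.

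*$\Lambda=E_8$,* so $n\ge6$. For the roots,
$$p_6=30(x,x)^3,\qquad4p_{10}=15(x,x)p_8-315(x,x)^5.$$
Thus $c_3=2$ and $12c_5=5c_4-1$. By (iii), $c_4\le1$, so $c_5$ is not an integer.

*$\Lambda=E_6$ or $E_7$,* so $n\ge5$. Let $O$ be the set of $54$ or $56$ minimal vectors of $\Lambda^\vee$. By (ii), $c_2=2$, and by (iii), $c_3<1$. So all vectors of $O$ have rank two. As $\sum_O\eta_u^2$ is a positive multiple of $h^2$, there are $u,u'\in O$ with $\eta_u^2\eta_{u'}^2\ne0$. Then $u\pm u'$ have rank four. One of these two vectors is a root or lies in $O$. Hence there is a root $\alpha$ of rank four.

If $u\in O$ and $(u,\alpha)=1$, then $\alpha-u\in O$, so the image of $q_u$ lies in that of $q_\alpha$. These $u$ span $W$. Therefore $\dim Q=4$ and $n=5$. Take for $\lambda$ the primitive vector of $\Lambda^0$ on the line of $\alpha$. Every $\alpha_D$ lies in the corresponding root lattice, so it is no shorter. **q.e.d.**

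### 4.3. The cubic fourfold.

Take $\lambda$ as in (4.2.1), and normalize as in (2.3.2). In cases (A) and (C) the non-linear components have $\sum\kappa_D\ge42$. So $\mu=1$, and (2.3.1) gives
$$E\cdot\beta=-2,\qquad E\cdot\beta_0=-3.$$

In particular $\theta$ is integral. For each non-linear $D$ we have
$$\kappa_D\le\tfrac23\,t(D)\deg D+\tfrac13\cdot12\nu_D.$$
In type I this reads $3\le2b/\epsilon+b\epsilon$. In order $6$, either $w(D)=1$ and $t(D)=2$, or $w(D)\ge2$. In orders $4$ and $3$ it follows from $w(D)\ge1$. If $\chi>1$, summing gives $42\le24+16$. So $\chi=1$, and $E$ is a family of theta divisors.

The leading term of the equation of $E$ along the zero section is a section of $\operatorname{Sym}^j\mathcal T(-3)$ on $\mathbf P^5$. Hence $j\ge3$. By [CM], an indecomposable principally polarized fivefold whose theta divisor has a point of multiplicity $j\ge3$ has $j=3$. Moreover it is a hyperelliptic Jacobian or the intermediate Jacobian of a smooth cubic threefold.

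In the hyperelliptic case, a fiber of the Gauss map of $E_x$ consists of the points $\pm p_1\pm\dots\pm p_4$. These are the values at $x$ of conjugates of $s_\lambda$. Two of them differ by $2p_1$, which moves on a curve. This gives a vector of rank one, contrary to assumption.

So $A_x$ is the intermediate Jacobian of a cubic threefold, namely the tangent cone to $E_x$ at the origin [B2]. Now $H^0(\operatorname{Sym}^3\mathcal T(-3))$ is the space of cubic forms on $\mathbf P^{5\vee}$. Thus the tangent cones are the hyperplane sections of a single cubic fourfold $Y$ with isolated singularities. The variation $V$ is that of $Y$, up to a quadratic character.

By (1.1.2) the character is unramified along non-linear divisors, so the non-linear part of $\Delta$ is $Y^\vee$. Its degree is $48-\sum(m_y+m'_y)\ge42$, where $m_y\ge m_y'$ are the Milnor numbers of $Y$ and of a general hyperplane section at a singular point $y$. Along the hyperplane dual to $y$, the variation of $Y$ has $\operatorname{rk}(\tau-1)\le m'_y\le3$. So the character is trivial, again by (1.1.2).

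Finally, $W$ is the primitive cohomology of a cubic surface, so $r=6$. By (1.2.2), $47\le\kappa\le48-\sum m_y$. Thus $Y$ has at most one node, and Theorem (0.2) is proved.

## 5. Proof of Theorem (0.1).

Smoothness of $X$ will rule out (b) with $k\ge3$. In the other cases we change the fibration so that it carries a theta divisor. This determines $X$ birationally.

### 5.1. Fibrations.

Let $q$ be the Beauville–Bogomolov form. By Meyer's theorem there is a primitive isotropic class $\ell\in H^2(X,\mathbf Z)$. For any such $\ell$ we use the following results.

1. $X$ deforms to a manifold with a Lagrangian fibration $f$ defined by a multiple of $\ell$ [EM, OA1], and the base is $\mathbf P^n$ [OA2]. The fibration persists under small deformations on which $\ell$ stays of type $(1,1)$. See [FWZ4, Prop. 2.1].
2. $f^*\mathcal O(1)$ is primitive [KV1, KV2], so we may take it to be $\ell$.
3. If $X$ is projective of Picard number two, the general singular fibers are reduced [KOS, Cor. 1.2]. In type I they are cycles of $\mathbf P^1$-bundles.

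Let $u$ be an integral class with $q(u,\ell)>0$. For a very general deformation, the periods of integral classes $v\in\ell^\perp$ are dense in $\mathbf C$. So a small deformation makes some $u+v$ of type $(1,1)$. Take $X$ very general with this property.

Then $X$ is projective of Picard number two, and its transcendental Hodge structure has dimension $b_2-2$ and endomorphism algebra $\mathbf Q$. By Matsushita's isomorphism $R^1f_*\mathcal O\cong\Omega^1$ [M], $V=R^1f_*\mathbf Q$ is a large Lagrangian variation. So Theorem (0.2) applies.

We will use the following remark on lattices. Suppose the transvections $1+(\cdot,\gamma)\gamma$ form one conjugacy class in the monodromy group, and the $\gamma$ span a lattice $P$. Then every invariant lattice can be scaled to lie between $P$ and $P^\vee$.

### 5.2. Case (b) with $k\ge3$ does not occur.

**(5.2.1) Lemma.** *Suppose all branches of $\Delta$ through $x$ have type I, with pairwise orthogonal primitive vanishing cycles $\delta_i$. Then the $\delta_i$ span a saturated sublattice of $H_1$ of a smooth fiber.*

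**Proof.** Let $\mathcal U$ be a small ball around $x$. Since $X$ is smooth and $f$ is equidimensional, removing a codimension-two subset of $\mathcal U$ does not change $H_1(f^{-1}\mathcal U)$. By Item 3 and the Leray sequence with coefficients $\mathbf Q/\mathbf Z$, this group is $H_1(\text{fiber})/\langle\delta_i\rangle$.

Let $\xi$ be in the saturation. The period one-forms of $\xi$ and the $\delta_i$ extend over $\mathcal U$. Their Hamiltonian flows are commuting $\mathbf C^*$-actions on $f^{-1}\mathcal U$.

The action of $\delta_i$ has fixed points on nearby singular fibers, hence on $f^{-1}(x)$. So it lies in the affine part of $\operatorname{Aut}^0f^{-1}(x)$. By Borel's theorem these actions have a common fixed point, and it is also fixed by the action of $\xi$. So $\xi$, being the class of an orbit of this circle action, vanishes in $H_1(f^{-1}\mathcal U)$. **q.e.d.**

Suppose $V$ is as in (b) with $k\ge3$. The sextic is very general, because $T$ is. Let $\widetilde C\to C$ be the double cover of a smooth plane curve, and let $P=H_1(\widetilde C,\mathbf Z)^-$. Then $P^\vee=\frac12(1-\iota)H_1(\widetilde C,\mathbf Z)$ and $P^\vee/P\cong H_1(C,\mathbf F_2)$. Moreover $P/2P^\vee$ is the group of even sets of branch points modulo complements.

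A tangency with the sextic has a vanishing cycle $\gamma\in P$. A node of $C$ has two vanishing cycles $\delta,\iota\delta$; set $\delta^-=\frac12(\delta-\iota\delta)$. By Lefschetz the $\gamma$ and $\delta^-$ generate $P^\vee$.

A node on the sextic gives a chain $\delta,\gamma,\iota\delta$, so $2\delta^-$ is a difference of two cycles $\gamma$. The $\gamma$ also generate $P/2P^\vee$, hence they span $P$. Since $H_1(C,\mathbf F_2)$ is irreducible, the homology lattice of $f$ is $P$ or $P^\vee$.

*The lattice is $P$.* Take the union of a general line and a general curve of degree $k-1$. The primitive vanishing cycles $2\delta_i^-$ are independent. But $\sum(\delta_i+\iota\delta_i)=0$, so $\sum\delta_i^-=\sum\delta_i\in P$. This contradicts (5.2.1).

*The lattice is $P^\vee$.* A general sextic is tangent at nine points to some smooth cubic $C_0$ over which the cover does not split. Indeed, start from $C_0$ and a reduced divisor $R\in|\mathcal O_{C_0}(3)\otimes\eta|$ with $\eta$ of order two, and choose a smooth sextic cutting out $2R$. The configuration deforms with the sextic, because $H^1(\mathcal O_{C_0}(3)(-R))=0$.

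Add to $C_0$ a general curve of degree $k-3$. Neither component splits, so the primitive vanishing cycles $\gamma_1,\dots,\gamma_9$ and $\delta_i^-$ are independent. On a nearby smooth curve, cut the part close to $C_0$ along the nine vanishing arcs and along a loop, so that the cover becomes trivial. The boundary of one sheet shows that $\sum\gamma_j+\sum\delta_i^-\in2P^\vee$. Again this contradicts (5.2.1).

### 5.3. A fibration with a theta divisor.

In the remaining cases all components of $\Delta$ have type I, and one of them has degree greater than $6n+6$. By (2.2.1) its vanishing cycles span a unimodular lattice. So the invariant lattice is unique up to scale, and $f$ is generically a torsor under the family of Jacobians or intermediate Jacobians.

Normalize $q$ by $\int y^{2n}=(2n-1)!!\,q(y)^n$. Let $\theta$ be a rational class on $X$ restricting to the principal polarization. Then $q(\theta,\ell)=1$.

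Let $B\subset\mathbf P^n$ be the complement of a suitable subset of codimension two, so that $R^1f_*\mathbf Z=j_*V_{\mathbf Z}$ over $B$. The primitive integral cohomology of the $K3$ surface or of the cubic contains a hyperbolic plane. It maps to $H^1(B,j_*V_{\mathbf Z})$, isometrically up to sign for the cup product over a line.

These classes lift to $H^2(f^{-1}B,\mathbf Z)=H^2(X,\mathbf Z)$, because the obstruction is a torsion element of the torsion-free group $H^3(B,\mathbf Z)$. For two lifts,
$$\int_X yy'\theta^{n-1}\ell^{n-1}=(n-1)!\,q(y,y'),$$
so $q(y,y')$ is, up to sign, their cup product over a line. Thus there are integral classes $\ell',u$ with $q(\ell')=0$ and $q(\ell',u)=1$.

Repeat (5.1) and (5.2) with $\ell'$ and $u$. Now $X$ carries a line bundle which is a principal polarization on the fibers. The generic fiber is therefore the torsor of line bundles of class $\theta$. This is $\operatorname{Pic}^{n-1}$ for Jacobians. For cubic threefolds it is the trivial torsor, since their theta divisor is canonical.

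*Case* (c). The cubic cannot have a node. Over the dual hyperplane the fiber would have two components, distinguished by the theta bundle, and the Picard number would be at least three. For a smooth cubic, the intermediate Jacobian fibration has a compactification which is a deformation of $\widetilde{\mathcal M}_4$ [LSV, Sa].

*Cases* (a) *and* (b) *with $k\le2$.* Here $X$ is birational to the moduli space of sheaves with Mukai vector $(0,dH,0)$ on a $K3$ surface with Picard group $\mathbf ZH$. If $d=1$, this is a deformation of $K3^{[n]}$. If $d=H^2=2$, it is birational to $\widetilde{\mathcal M}_4$ by [OG, §2], since $\operatorname{Pic}^4\cong\operatorname{Pic}^6$ for hyperelliptic curves. In all other cases it is singular, locally factorial and terminal [KLS], so it is not birational to a smooth projective symplectic variety [N].

Birational irreducible symplectic manifolds are deformation equivalent [H]. So $X$ is a deformation of $K3^{[n]}$, which has $b_2=23$, or of $\widetilde{\mathcal M}_4$, which has $b_2=24$ [Ra]. This proves Theorem (0.1).
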